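\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[letterpaper,margin=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem*{remark}{Remark}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}{Corollary}[theorem]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem*{introA}{Theorem \ref{thm:surfaces}}
\newtheorem*{introB}{Corollary \ref{cor:passport}}
\newtheorem*{introC}{Theorem \ref{thm:pentagon}}
\newtheorem*{introD}{Theorem \ref{thm:galois}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\Fh}{\widehat{F}}
\newcommand{\Gh}{\widehat{\Gamma}}
\newcommand{\GT}{\widehat{\mathrm{GT}}}
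\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\title{Homotopy Field Theories and the Coarse Grothendieck--Teichm\"uller Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The coarse Grothendieck--Teichm\"uller group $\GT_0$ is defined by the first two of Drinfeld's three relations. We determine its orbits on dessins d'enfants. The main step is a classification of profinite surfaces with a finite structure group, which we derive from a formula for the amplitudes of two-dimensional homotopy field theories. As applications, we show that the profinite pentagon relation does not follow from the other two relations, and that $\GT_0$ is not isomorphic to the absolute Galois group of any number field.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
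The absolute Galois group $G_{\Q}$ acts faithfully on dessins d'enfants, and Grothendieck \cite{Gr} asked for combinatorial descriptions of this group and of its orbits. The work of Drinfeld \cite{Dr} and Ihara \cite{Ih3} gives inclusions
\[
G_{\Q}\subseteq \GT\subseteq \GT_0 .
\]
Here $\GT_0$ is a group of automorphisms of the free profinite group on two generators. It is cut out by two relations which express the symmetries of the thrice-punctured sphere. The Grothendieck--Teichm\"uller group $\GT$ is obtained by imposing a third relation, the pentagon. Whether these inclusions are equalities is the basic question of the subject (see \cite{HS2}, \cite{LS}).

A different set of invariants of covers of surfaces is provided by homotopy field theories (HFTs), introduced by Turaev \cite{Tu2}. Their extended versions in dimension $2$ were classified by S\"ozer \cite{So}. In this paper, we apply HFT amplitudes to the group $\GT_0$. We describe its orbits on dessins completely, and we prove that the second inclusion above is strict.

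\subsection{Main results}
By \cite{So}, a $2$-dimensional extended HFT with target $K(G,1)$ and values in algebras is a quasi-biangular $G$-algebra, considered up to compatible graded Morita contexts. Over $\C$ such an algebra has a normal form consisting of a finite $G$-set, a $2$-cocycle, and a system of weights (\cite{Da}, \cite{So}). A connected surface whose holonomy generates $G$ only meets the fixed points of this $G$-set, and over a fixed point the theory is invertible. We check this directly for the group algebras of all finite extensions of $G$. These theories count lifts of the holonomy, and the counts determine the surface after profinite completion.

To state the result, consider a group
\begin{equation}\label{eq:Gamma}
\Gamma=\Big\langle a_1,b_1,\dots,a_g,b_g,c_1,\dots,c_r \ \Big|\ \prod_{i}[a_i,b_i]\prod_j c_j=1,\ \ c_j^{m_j}=1\Big\rangle ,
\end{equation}
where $g\geq 0$, $r\geq 1$, and $1\leq m_j\leq\infty$. For $\lambda\in\Zh^{\times}$, an automorphism of the profinite completion $\Gh$ has \textit{weight} $\lambda$ if it sends each $c_j$ to a conjugate of $c_j^{\lambda}$. Two epimorphisms onto a finite group $G$ are \textit{$\lambda$-concordant} if their boundary conjugacy classes and their lifting invariants differ by the $\lambda$-th power (Definition \ref{def:concordant}). This is a finite condition, which involves only the central extensions of $G$.

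\begin{introA}
Let $\rho,\rho':\Gh\to G$ be epimorphisms onto a finite group. If $\rho'$ is $\lambda$-concordant to $\rho$, then $\rho'=\rho\circ\alpha$ for an automorphism $\alpha$ of $\Gh$ of weight $\lambda$. The converse holds if $m_r=\infty$.
\end{introA}

There is no hypothesis on the genus or on the number of boundary components. For $\Gamma=\mathrm{PSL}_2(\Z)$, the automorphisms which have a weight are the elements of $\GT_0$ composed with inner automorphisms. Consequently, monodromy groups, conjugacy classes, and lifting invariants form a complete and computable system of invariants for the $\GT_0$-orbits of dessins (Theorem \ref{thm:orbits}). For alternating and symmetric monodromy the answer is especially simple.

\begin{introB}
Consider two subgroups of index $d\geq 8$ in $\mathrm{PSL}_2(\Z)$ whose monodromy groups contain $A_d$. Their conjugacy classes lie in the same $\GT_0$-orbit if and only if the subgroups have the same cusp widths and the same numbers of elliptic points of orders $2$ and $3$.
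\end{introB}

Theorem \ref{thm:surfaces} also produces elements of $\GT_0$ with prescribed action on a given quotient. For example, $\GT_0$ maps onto its pro-$\ell$ version for every prime $\ell\geq5$ (Proposition \ref{prop:prol}). By prescribing the action on the homology of Fermat curves, we obtain the following two theorems.

\begin{introC}
The subgroup $\GT$ has infinite index in $\GT_0$. Moreover, there are two dessins of degree $1421$ which lie in the same $\GT_0$-orbit and in different $\GT$-orbits.
\end{introC}

\begin{introD}
The profinite group $\GT_0$ is not isomorphic to the absolute Galois group of any number field.
\end{introD}

Our method does not decide whether $G_{\Q}=\GT$.

\subsection{Related works}
Lemma \ref{lem:normal} corresponds to part of the normal form of Davidovich \cite{Da} and S\"ozer \cite[Sections 4.3--4.5]{So}. The use of HFTs to count lifts of surface group representations is due to Turaev (\cite{Tu1}, \cite{Tu2}), who generalized formulas of Frobenius and Mednykh. Proposition \ref{prop:formula} is a version with boundary of \cite[Theorem 1.1]{Tu1}, and Turaev points out that such versions exist. We include a proof of the exact form that we need. What we add is the passage from these counts to automorphisms of $\Gh$, and its consequences.

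Lifting invariants go back to Serre \cite{Se} and Fried \cite{Fr}, and Ellenberg \cite{El} studied them as invariants of dessins. The new part of Theorem \ref{thm:orbits} is that they suffice. For discrete mapping class groups, invariants of this kind are complete in a stable range: for many branch points by the theorem of Conway--Parker and Fried--V\"olklein \cite{FV}, and for large genus by Livingston \cite{Li} and Dunfield--Thurston \cite{DT}. These theorems give no information on a sphere with three marked points. A related rigidity theorem for prosolvable completions of closed surface groups is proved in \cite{JM}.

Harbater and Schneps \cite{HS2} identified $\GT_0$ and $\GT$ with groups of outer automorphisms of the fundamental groups of $M_{0,4}$ and $M_{0,5}$. Upper approximations to the orbits and to the finite quotients of these groups were developed in \cite{HS1}, \cite{Gu}, and \cite{DG}. In these approximations the difficulty is to decide which finite solutions of the relations come from profinite ones. For the associated graded Lie algebras, the pentagon is known to be independent of the other relations (see \cite{Ih1}, \cite{Ih2}). This does not answer the profinite question, for the same reason. To our knowledge, no element of $\GT_0$ was previously known to lie outside $G_{\Q}$.

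The consequence of the pentagon which we violate, Proposition \ref{prop:cocycle}, is a form of Ihara's factorization of the beta function \cite{Ih4}. We prove it in Appendix \ref{app} by a determinant argument in the spirit of Alekseev, Enriquez, and Torossian \cite{AET}.

\medskip
\noindent\textbf{Conventions.}
The letter $G$ denotes a finite group with identity element $e$, unless stated otherwise. We write $[u,v]=uvu^{-1}v^{-1}$ and $\Ad(u)(v)=uvu^{-1}$, and $u\sim v$ means that $u$ and $v$ are conjugate. The group of all complex roots of unity is $\mu$. For $\lambda\in\Zh$, the power $u^{\lambda}$ is defined whenever $u$ has finite order or lies in a profinite group. Homomorphisms of profinite groups are continuous, and $H'$ is the closed commutator subgroup of a profinite group $H$.

\section{The Amplitudes of $G$-surfaces}
In this section, we compute the number of lifts of a $G$-surface along a finite extension of $G$. We then show that this number depends only on the concordance class of the surface.

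\subsection{$G$-surfaces and lifting invariants}
Let $\pi$ be the group \eqref{eq:Gamma} with all $m_j=\infty$. It is the fundamental group of an oriented surface of genus $g$ with $r$ boundary circles. By a \textit{$G$-surface} we mean a homomorphism $\rho:\pi\to G$, and we call it \textit{full} if it is surjective.

By a \textit{central extension} of $G$ we always mean a central extension $1\to\mu\to\widetilde G\to G\to 1$. Such a group $\widetilde G$ is locally finite.

\begin{definition}
An element $u\in G$ is \textit{regular} in $\widetilde G$ if distinct lifts of $u$ are not conjugate. Equivalently, the lifts of $u$ commute with the lifts of all elements of the centralizer $C_G(u)$.
\end{definition}

If $u$ is regular and $\lambda\in\Zh^{\times}$, then every conjugate of $u^{\lambda}$ is regular. Given a $G$-surface $\rho$ and lifts $\tilde c=(\tilde c_1,\dots,\tilde c_r)$ of the elements $\rho(c_j)$, the \textit{lifting invariant} is
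\[
\langle\rho;\tilde c\rangle=\prod_{i=1}^g[\tilde a_i,\tilde b_i]\prod_{j=1}^r\tilde c_j\ \in\mu ,
\]
where $\tilde a_i$ and $\tilde b_i$ are arbitrary lifts of $\rho(a_i)$ and $\rho(b_i)$.

\begin{definition}\label{def:concordant}
Let $\lambda\in\Zh^{\times}$. A $G$-surface $\rho'$ is \textit{$\lambda$-concordant} to a $G$-surface $\rho$ if the following conditions hold.
\begin{enumerate}[(i)]
\item For every $j$ we have $\rho'(c_j)\sim\rho(c_j)^{\lambda}$.
\item Let $\widetilde G$ be a central extension in which all $\rho(c_j)$ are regular. Let $\tilde c_j$ be a lift of $\rho(c_j)$, and let $\tilde c_j'$ be the unique lift of $\rho'(c_j)$ which is conjugate to $\tilde c_j^{\lambda}$. Then $\langle\rho';\tilde c'\rangle=\langle\rho;\tilde c\rangle^{\lambda}$.
\end{enumerate}
\end{definition}

Multiplying one $\tilde c_j$ by $\xi\in\mu$ multiplies both sides in (ii) by $\xi^{\lambda}$. Hence it suffices to test one choice of lifts, and the split extension imposes no condition. The group $H^2(G,\mu)$ is finite, and its classes are represented by cocycles whose values have order dividing $|G|$. Therefore concordance is a finite condition, and it depends only on $\lambda$ modulo $|G|^2$.

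\subsection{The quasi-biangular $G$-algebra of an extension}
Let $p:E\to G$ be a surjection of finite groups with kernel $N$. The group algebra $A=\C[E]$ is strongly $G$-graded, with $A_u$ spanned by $p^{-1}(u)$ and $A_e=\C[N]$. With the inner product which takes the coefficient of $1$ in a product, it is a quasi-biangular $G$-algebra in the sense of \cite{So}. The $G$-set of its normal form is the set of irreducible characters of $N$. The next lemma gives the part of the normal form that we need. We denote by $\eps_{\chi}\in A_e$ the central idempotent of an irreducible character $\chi$.

\begin{lemma}\label{lem:normal}
Let $\chi$ be the character of an irreducible representation $R:N\to \mathrm{GL}(V)$.
\begin{enumerate}[(i)]
\item If $w\in A_u$ commutes with $A_e$, then $w\eps_{\chi}=0$ unless $u$ fixes $\chi$.
\item Assume that $G$ fixes $\chi$. Then $A\eps_{\chi}=\End(V)\otimes T$, where $\End(V)=A_e\eps_\chi$ and $T$ is a twisted group algebra of $G$. The homogeneous units of finite order in $T$ form a central extension $G_{\chi}$ of $G$. For every $d\in E$ we can write
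\[
d\eps_{\chi}=R_d\otimes\tau_d ,
\]
where $\tau_d\in G_{\chi}$ is a lift of $p(d)$ and $R_d\in\mathrm{GL}(V)$ has finite order.
\end{enumerate}
\end{lemma}
\begin{proof}
In (i), the element $w\eps_{\chi}$ equals both $\eps_{\chi}w$ and $\eps_{u\chi}w$. It vanishes if the idempotents $\eps_\chi$ and $\eps_{u\chi}$ are orthogonal.

In (ii), the idempotent $\eps_{\chi}$ is central in $A$, and $\End(V)$ is a unital matrix subalgebra of $A\eps_{\chi}$. Hence $A\eps_{\chi}=\End(V)\otimes T$, where $T$ is the centralizer of $\End(V)$. This centralizer is graded, and $A_u\eps_{\chi}=\End(V)\otimes T_u$ has dimension $\chi(1)^2$. Thus $T_u$ is a line, and it is spanned by a unit because $A_u$ contains units. Since $H^2(G,\C^{\times})=H^2(G,\mu)$, we may choose a homogeneous basis of $T$ whose cocycle takes values in $\mu$. The homogeneous units of finite order are then the $\mu$-multiples of the basis vectors. Take $\tau_d$ to be any of them in degree $p(d)$. As $d$ and $\tau_d$ have finite order, so does $R_d$.
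\end{proof}

\subsection{Counting lifts}
Let $D=(D_1,\dots,D_r)$ be conjugacy classes of $E$. For a $G$-surface $\rho$, let $n(\rho;E,D)$ be the number of homomorphisms $\psi:\pi\to E$ with $p\psi=\rho$ and $\psi(c_j)\in D_j$ for all $j$. Up to normalization, this is the amplitude of $\rho$ in the HFT defined by $A$. It is zero unless each $D_j$ contains an element $d_j$ with $p(d_j)=\rho(c_j)$. We put $\kappa_j=|D_j|/|p(D_j)|$.

\begin{prop}\label{prop:formula}
Let $\rho$ be full, and let $d_j\in D_j$ satisfy $p(d_j)=\rho(c_j)$. Then
\begin{equation}\label{eq:formula}
n(\rho;E,D)=\frac{\kappa_1\cdots\kappa_r}{|N|}\sum_{\chi}\chi(1)^{2-r}\Big(\frac{|N|}{\chi(1)}\Big)^{2g}\,\langle\rho;\tau_{d_1},\dots,\tau_{d_r}\rangle\prod_{j=1}^r\tr R_{d_j}.
\end{equation}
The sum runs over the $G$-fixed irreducible characters $\chi$ of $N$ for which all $\rho(c_j)$ are regular in $G_{\chi}$. In the term of $\chi$, one may use any decompositions $d_j\eps_{\chi}=R_{d_j}\otimes\tau_{d_j}$ as in Lemma \ref{lem:normal}.
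\end{prop}
\begin{proof}
Let $K_j\in A$ be the sum of the $\kappa_j$ elements of $D_j$ which lie over $\rho(c_j)$. Let $H_i$ be the sum of the commutators $[a,b]$ over all $a\in p^{-1}(\rho(a_i))$ and $b\in p^{-1}(\rho(b_i))$. These elements are homogeneous and commute with $A_e$. Hence $w=H_1\cdots H_gK_1\cdots K_r$ is a central element of $A_e$, and $n(\rho;E,D)$ is the coefficient of $1$ in $w$. Writing $w\eps_{\chi}=w_{\chi}\eps_{\chi}$ with $w_\chi\in\C$, we have
\begin{equation}\label{eq:plancherel}
n(\rho;E,D)=\frac1{|N|}\sum_{\chi}\chi(1)^2w_{\chi}.
\end{equation}

We first show that only $G$-fixed characters contribute. Assume that $w_{\chi}\neq0$, so that all $K_j\eps_{\chi}$ and $H_i\eps_{\chi}$ are nonzero. By Lemma \ref{lem:normal}(i), each $\rho(c_j)$ fixes $\chi$. Put $u=\rho(a_i)$ and $v=\rho(b_i)$. The same lemma applies to $H_i$, to $\sum_a aba^{-1}$ for fixed $b$, and to $\sum_b ba^{-1}b^{-1}$ for fixed $a$. Since $\eps_\chi H_i=H_i\eps_\chi\neq0$, it shows that $[u,v]$, $uvu^{-1}$, and $vu^{-1}v^{-1}$ fix $\chi$. These three elements generate $\langle u,v\rangle$. As $\rho$ is full, $G$ fixes $\chi$.

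Now let $\chi$ be $G$-fixed. Schur orthogonality gives, for every $X\in\End(V)$,
\begin{equation}\label{eq:schur}
\sum_{k\in N}R(k)XR(k)^{-1}=\frac{|N|}{\chi(1)}\tr X,\qquad \sum_{k\in N}\tr(R(k)X)\,R(k)^{-1}=\frac{|N|}{\chi(1)}X .
\end{equation}
Fix $a_0$ over $u$ and $b_0$ over $v$, and write $a=ka_0$ and $b=k'b_0$ with $k,k'\in N$. We sum $[a,b]\eps_\chi$ over $k$ by the first identity and then over $k'$ by the second. This gives
\[
H_i\eps_{\chi}=\frac{|N|}{\chi(1)}\sum_{k'\in N}\tr\big(R(k')R_{b_0}\big)R_{b_0}^{-1}R(k')^{-1}\otimes[\tau_{a_0},\tau_{b_0}]
=\Big(\frac{|N|}{\chi(1)}\Big)^2\, 1\otimes[\tau_{a_0},\tau_{b_0}].
\]

The elements of $D_j$ over $\rho(c_j)$ form one orbit under conjugation by $E_j=p^{-1}(C_G(\rho(c_j)))$. Since $K_j$ commutes with $N$, the first identity in \eqref{eq:schur} gives
\[
K_j\eps_{\chi}=\kappa_j\frac{\tr R_{d_j}}{\chi(1)}\cdot\frac1{|E_j|}\sum_{h\in E_j}1\otimes\tau_h\tau_{d_j}\tau_h^{-1}.
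\]
The map $h\mapsto[\tau_h,\tau_{d_j}]$ is a character of $E_j$. It is trivial exactly when $\rho(c_j)$ is regular in $G_{\chi}$. So the average above is $1\otimes\tau_{d_j}$ in the regular case and zero otherwise. Multiplying these expressions and substituting in \eqref{eq:plancherel} proves \eqref{eq:formula}.
\end{proof}

Let $n^{\mathrm{full}}(\rho;E,D)$ be the number of surjective homomorphisms among those counted by $n(\rho;E,D)$. We write $D^{\lambda}=(D_1^{\lambda},\dots,D_r^{\lambda})$.

\begin{prop}\label{prop:invariance}
Let $\rho$ and $\rho'$ be full $G$-surfaces, and assume that $\rho'$ is $\lambda$-concordant to $\rho$. Then for all $E$ and $D$ we have
\[
n(\rho';E,D^{\lambda})=n(\rho;E,D)\qquad\text{and}\qquad n^{\mathrm{full}}(\rho';E,D^{\lambda})=n^{\mathrm{full}}(\rho;E,D).
\]
\end{prop}
\begin{proof}
If $\rho(c_j)\notin p(D_j)$ for some $j$, then $\rho'(c_j)\notin p(D_j^{\lambda})$ and all four numbers vanish. Otherwise, choose $d_j\in D_j$ over $\rho(c_j)$, and choose $h_j\in E$ such that $d_j'=h_jd_j^{\lambda}h_j^{-1}$ lies over $\rho'(c_j)$. We compare \eqref{eq:formula} for the two surfaces. The numbers $\kappa_j$ and the ranges of summation are the same. For a character $\chi$ in this range we may take
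\[
R_{d_j'}=R_{h_j}R_{d_j}^{\lambda}R_{h_j}^{-1},\qquad \tau_{d_j'}=\tau_{h_j}\tau_{d_j}^{\lambda}\tau_{h_j}^{-1}.
\]
Let $\theta$ be the automorphism of the field $\Q(\mu)$ which raises roots of unity to the power $\lambda$. Since $R_{d_j}$ has finite order, $\tr R_{d_j'}=\theta(\tr R_{d_j})$. Concordance, applied to $G_{\chi}$, gives
\[
\langle\rho';\tau_{d_1'},\dots,\tau_{d_r'}\rangle=\theta\big(\langle\rho;\tau_{d_1},\dots,\tau_{d_r}\rangle\big).
\]
Hence $n(\rho';E,D^{\lambda})=\theta(n(\rho;E,D))$. The first equality follows because $n(\rho;E,D)$ is an integer.

Sorting the lifts by their images, we obtain
\[
n(\rho;E,D)=\sum_{E_0}\sum_{C}n^{\mathrm{full}}(\rho;E_0,C).
\]
Here $E_0$ runs over the subgroups of $E$ with $p(E_0)=G$, and $C$ runs over the tuples of conjugacy classes of $E_0$ with $C_j\subseteq D_j$. The map $C\mapsto C^{\lambda}$ is a bijection between the tuples for $D$ and those for $D^{\lambda}$. The second equality now follows by induction on $|E|$.
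\end{proof}

\section{The Classification of Profinite $G$-surfaces}
In this section, we turn the equalities of Proposition \ref{prop:invariance} into automorphisms. Let $\Gamma$ be the group \eqref{eq:Gamma}. We regard a homomorphism $\Gh\to G$ as a $G$-surface by composing it with $\pi\to\Gh$.

\begin{theorem}\label{thm:surfaces}
Let $\rho,\rho':\Gh\to G$ be epimorphisms onto a finite group. If $\rho'$ is $\lambda$-concordant to $\rho$, then $\rho'=\rho\circ\alpha$ for an automorphism $\alpha$ of $\Gh$ of weight $\lambda$. The converse holds if $m_r=\infty$.
\end{theorem}
\begin{proof}
Let $U\subseteq\ker\rho$ be an open normal subgroup of $\Gh$. Put $E=\Gh/U$, and let $p:E\to G$ be induced by $\rho$. Let $D_j$ be the conjugacy class of $c_jU$. The projection $\pi\to E$ shows that $n^{\mathrm{full}}(\rho;E,D)>0$. By Proposition \ref{prop:invariance}, there is a surjection $\psi:\pi\to E$ with $p\psi=\rho'$ and $\psi(c_j)\in D_j^{\lambda}$. If $m_j$ is finite, then the elements of $D_j^{\lambda}$ have order dividing $m_j$. Hence $\psi$ factors through $\Gh$.

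The sets of such maps $\psi$ are finite and nonempty, and they form an inverse system as $U$ shrinks. An element of the inverse limit is an endomorphism $\alpha$ of $\Gh$ with $\rho\alpha=\rho'$. It is surjective, because it is surjective on every finite quotient. The elements $\alpha(c_j)$ and $c_j^{\lambda}$ are conjugate in every finite quotient, hence in $\Gh$ by compactness. Finally, a surjective endomorphism of a finitely generated profinite group is an automorphism \cite[Proposition 2.5.2]{RZ}.

Conversely, let $m_r=\infty$ and let $\rho'=\rho\alpha$ with $\alpha$ of weight $\lambda$. Condition (i) of Definition \ref{def:concordant} is clear. Let $\widetilde G$ be as in condition (ii). Since $\mu$ is divisible, we can choose the lifts so that $\tilde c_j^{\,m_j}=1$ whenever $m_j$ is finite. We then adjust $\tilde c_r$ so that $\langle\rho;\tilde c\rangle=1$. Together with lifts of $\rho(a_i)$ and $\rho(b_i)$, these elements define a homomorphism $\tilde\rho:\Gh\to\widetilde G$ with finite image. The homomorphism $\tilde\rho\alpha$ lifts $\rho'$ and sends $c_j$ to a conjugate of $\tilde c_j^{\lambda}$. Therefore $\tilde\rho\alpha(c_j)=\tilde c_j'$, and $\langle\rho';\tilde c'\rangle=1$.
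\end{proof}

\begin{cor}\label{cor:profinite}
Let $\rho,\rho':\Gh\to G$ be epimorphisms onto a profinite group. Assume that $\rho'$ is $\lambda$-concordant to $\rho$ in every finite quotient of $G$. Then $\rho'=\rho\circ\alpha$ for an automorphism $\alpha$ of weight $\lambda$.
\end{cor}
\begin{proof}
The group $\operatorname{Aut}(\Gh)$ is compact. For each finite quotient of $G$, the automorphisms of weight $\lambda$ which solve the problem in that quotient form a nonempty closed subset. These subsets form a filtered family, so their intersection is nonempty.
\end{proof}

The next corollary is not used below. It is the profinite counterpart of the stable theorems of \cite{Li} and \cite{DT}, and it holds in every genus.

\begin{cor}
Let $\Sigma$ be a closed connected oriented surface of positive genus. Two epimorphisms $\rho,\rho':\pi_1(\Sigma)\to G$ onto a finite group differ by an automorphism of $\widehat{\pi_1(\Sigma)}$ if and only if $\rho_*[\Sigma]$ and $\rho'_*[\Sigma]$ generate the same subgroup of $H_2(G,\Z)$.
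\end{cor}
\begin{proof}
Take $r=1$ and $m_1=1$. The lifting invariant $\langle\rho;1\rangle$ is the value of the class of $\widetilde G$ on $\rho_*[\Sigma]$. Since $H^2(G,\mu)=\operatorname{Hom}(H_2(G,\Z),\mu)$, concordance means that $\rho'_*[\Sigma]=\lambda\rho_*[\Sigma]$. This proves sufficiency. Conversely, the subgroup generated by $\rho_*[\Sigma]$ is the image of $H_2(\widehat{\pi_1(\Sigma)},\Zh)\cong\Zh$, so it is unchanged by automorphisms.
\end{proof}

\section{The Orbits of the Coarse Grothendieck--Teichm\"uller Group}
\subsection{The group $\GT_0$ and the modular group}
Let $F$ be the free group on $x$ and $y$, and put $z=(xy)^{-1}$. For $f\in\Fh$ we write $f(u,v)$ for the image of $f$ under $x\mapsto u$, $y\mapsto v$. For $\lambda\in\Zh^{\times}$ we put $m=(\lambda-1)/2\in\Zh$.

\begin{definition}[\cite{Dr}, see also \cite{HS2}]
The group $\GT_0$ consists of the pairs $\gamma=(\lambda,f)\in\Zh^{\times}\times\Fh'$ such that $x\mapsto x^{\lambda}$, $y\mapsto f^{-1}y^{\lambda}f$ is an automorphism of $\Fh$, and
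\begin{align}
f(x,y)f(y,x)&=1,\tag{I}\\
f(z,x)z^mf(y,z)y^mf(x,y)x^m&=1.\tag{II}
\end{align}
The product is the composition of automorphisms. The subgroup $\GT$ consists of the pairs which also satisfy the pentagon relation
\begin{equation}
f(x_{12},x_{23}x_{24})f(x_{13}x_{23},x_{34})=f(x_{23},x_{34})f(x_{12}x_{13},x_{24}x_{34})f(x_{12},x_{23})\tag{III}
\end{equation}
in the profinite completion of the pure braid group on four strands, with its standard generators $x_{ij}$.
\end{definition}

From now on, $\Gamma=\mathrm{PSL}_2(\Z)$. This is the quotient of the braid group $B_3=\langle\sigma_1,\sigma_2\rangle$ by its center. Put $s=\sigma_1\sigma_2\sigma_1$ and $t=\sigma_1\sigma_2$. Then
\[
\Gamma=\langle s,t,\sigma_1\mid st\sigma_1=s^2=t^3=1\rangle\cong \Z/2*\Z/3 ,
\]
which is the group \eqref{eq:Gamma} with $g=0$, $(c_1,c_2,c_3)=(s,t,\sigma_1)$, and $(m_1,m_2,m_3)=(2,3,\infty)$. We identify $F$ with the kernel of $\Gamma\to S_3$ by $x=\sigma_1^2$ and $y=\sigma_2^2$. Conjugation by $s$ exchanges $x$ and $y$. Conjugation by $t$ acts by $x\mapsto y\mapsto z\mapsto x$.

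The following description of $\GT_0$ is essentially contained in \cite{Dr} and \cite{HS2}.

\begin{lemma}\label{lem:modular}
\begin{enumerate}[(i)]
\item For $\gamma=(\lambda,f)\in\GT_0$, the formulas $\sigma_1\mapsto\sigma_1^{\lambda}$ and $s\mapsto f^{-1}s$ define an automorphism $\alpha_{\gamma}$ of $\Gh$ of weight $\lambda$. It extends the action of $\gamma$ on $\Fh$ and induces the identity on $S_3$.
\item Every automorphism $\alpha$ of $\Gh$ of weight $\lambda$ has the form $\Ad(h)\circ\alpha_{\gamma}$ with $h\in\Gh$ and $\gamma=(\lambda,f)\in\GT_0$. If $\alpha$ induces the identity on $S_3$, then $h\in\Fh$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $f\in\Fh$. Under the formulas in (i), the element $t=s\sigma_1^{-1}$ is sent to $f^{-1}tx^{-m}=(y^mf)^{-1}t$. The equation $(f^{-1}s)^2=1$ is equivalent to (I). The equation $((y^mf)^{-1}t)^3=1$ is equivalent to
\[
x^mf(z,x)\cdot z^mf(y,z)\cdot y^mf(x,y)=1,
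\]
and hence to (II). So the formulas define an endomorphism of $\Gh$ exactly when (I) and (II) hold. This endomorphism induces the identity on $S_3$, and it sends $x$ to $x^{\lambda}$ and $y=sxs^{-1}$ to $f^{-1}y^{\lambda}f$. It is invertible exactly when its restriction to $\Fh$ is invertible.

By \cite{HR}, every element of finite order in $\Gh$ is conjugate into $\langle s\rangle$ or $\langle t\rangle$. The abelianization $\Z/6$ of $\Gamma$ is generated by $\sigma_1$, so $\alpha_{\gamma}$ acts on it by $\lambda$. Therefore $\alpha_{\gamma}(s)\sim s$ and $\alpha_{\gamma}(t)\sim t^{\lambda}$. This proves (i).

For (ii), note that $S_3$ has six generating pairs consisting of an element of order $2$ and an element of order $3$, and that they are all conjugate. So, after composing $\alpha$ with an inner automorphism, we may assume that it induces the identity on $S_3$. Write $\alpha(\sigma_1)=k\sigma_1^{\lambda}k^{-1}$. The image of $k$ in $S_3$ centralizes that of $\sigma_1$. Replacing $k$ by $k\sigma_1$ if necessary, we have $k\in\Fh$. Thus we may also assume that $\alpha(\sigma_1)=\sigma_1^{\lambda}$.

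Write $\alpha(s)=f^{-1}s$ with $f\in\Fh$. Relation (I) holds, so $f\equiv x^jy^{-j}$ modulo $\Fh'$ for some $j\in\Zh$. Replacing $\alpha$ by $\Ad(x^j)\circ\alpha$ replaces $f$ by $y^jfx^{-j}\in\Fh'$. Then $(\lambda,f)\in\GT_0$ by the first paragraph. The last assertion holds because $S_3$ has trivial center.
\end{proof}

\subsection{The orbits on dessins}
A \textit{dessin} is a finite transitive $F$-set, and a \textit{modular dessin} is a finite transitive $\Gamma$-set. The group $\GT_0$ acts on the isomorphism classes of both by twisting the action with $\alpha_{\gamma}$. A dessin $Y$ determines the modular dessin $\Gamma\times_FY$ together with an equivariant map to $\Gamma/F$. It is recovered as the fiber over the trivial coset.

\begin{definition}
Let $X$ and $X'$ be modular dessins, with actions $\rho$ and $\rho'$. A \textit{concordance} from $X'$ to $X$ is a bijection $\varphi:X'\to X$ such that $\varphi\rho'\varphi^{-1}$ has the same image $G$ as $\rho$, and is $\lambda$-concordant to $\rho$ as a $G$-surface for some $\lambda\in\Zh^{\times}$.
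\end{definition}

\begin{theorem}\label{thm:orbits}
Two modular dessins lie in the same $\GT_0$-orbit if and only if there is a concordance between them. Two dessins $Y$ and $Y'$ lie in the same $\GT_0$-orbit if and only if there is a concordance $\Gamma\times_FY'\to\Gamma\times_FY$ which commutes with the maps to $\Gamma/F$. In particular, both questions are decidable.
\end{theorem}
\begin{proof}
By Theorem \ref{thm:surfaces}, a bijection $\varphi$ is a concordance if and only if $\varphi\rho'\varphi^{-1}=\rho\alpha$ for an automorphism $\alpha$ which has a weight. Inner automorphisms do not change the isomorphism class of a modular dessin. So the first statement follows from Lemma \ref{lem:modular}.

Suppose that $Y'$ is the twist of $Y$ by $\alpha_{\gamma}$. Since $\alpha_{\gamma}$ induces the identity on $S_3$, the twist of $\Gamma\times_FY$ is isomorphic to $\Gamma\times_FY'$ over $\Gamma/F$. This isomorphism is a concordance. Conversely, let $\varphi$ be a concordance over $\Gamma/F$, and choose $\alpha$ as above. Both $\rho$ and $\rho\alpha$ cover the translation action on $\Gamma/F$, so $\alpha$ induces the identity on $S_3$. Thus $\alpha=\Ad(h)\alpha_{\gamma}$ with $h\in\Fh$. Restricting to the fibers over the trivial coset shows that $Y'$ is isomorphic to the twist of $Y$ by $\alpha_{\gamma}$.

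Decidability holds because there are finitely many bijections, and concordance is a finite condition on $\lambda$ modulo $|G|^2$.
\end{proof}

The conjugacy class of a subgroup $U\subseteq\Gamma$ of finite index corresponds to the modular dessin $\Gamma/U$. The cusp widths and the numbers of elliptic points of $U$ carry the same information as the cycle types of $\sigma_1$, $s$, and $t$ on $\Gamma/U$.

\begin{cor}\label{cor:passport}
Consider two subgroups of index $d\geq 8$ in $\mathrm{PSL}_2(\Z)$ whose monodromy groups contain $A_d$. Their conjugacy classes lie in the same $\GT_0$-orbit if and only if the subgroups have the same cusp widths and the same numbers of elliptic points of orders $2$ and $3$.
\end{cor}
\begin{proof}
The $\lambda$-th power of a permutation has the same cycle type, so the condition is necessary. Conversely, let $\rho,\rho':\Gamma\to S_d$ have the same three cycle types. By parity they have the same image $G$, which is $A_d$ or $S_d$. We show that they are $1$-concordant after relabeling.

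The permutation $\rho(t)$ has at least three cycles, each of length $1$ or $3$. Two of them have equal length, so $\rho(t)$ commutes with an odd permutation. The same is true of $\rho(s)$. Hence the $G$-conjugacy classes of $\rho(s)$ and $\rho(t)$ are determined by their cycle types. After conjugating $\rho'$ by a transposition if necessary, $\rho'(\sigma_1)$ is $G$-conjugate to $\rho(\sigma_1)$. This gives condition (i) of Definition \ref{def:concordant}.

By \cite{Sc}, the group $H^2(G,\mu)$ has order $2$. In the nonsplit extension, the lifts of $(12)(34)$ and $(13)(24)$ anticommute, and the lifts of an even permutation commute with the lifts of any permutation of disjoint support. Since $\rho(t)$ has at least three cycles and the action is transitive, $\rho(s)$ has at least two $2$-cycles, say $(12)$ and $(34)$. Then $(13)(24)\in G$ centralizes $\rho(s)$, and their lifts anticommute. So $\rho(s)$ is not regular in the nonsplit extension, and condition (ii) holds as well.
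\end{proof}

\subsection{The pro-$\ell$ quotients}
Let $\mathrm{GT}_0^{(\ell)}$ be the group defined like $\GT_0$, with $\Z_{\ell}$ in place of $\Zh$ and the free pro-$\ell$ group $F^{(\ell)}$ in place of $\Fh$.

\begin{prop}\label{prop:prol}
For every prime $\ell\geq5$, the natural map $\GT_0\to\mathrm{GT}_0^{(\ell)}$ is surjective.
\end{prop}
\begin{proof}
Let $G$ be the quotient of $\Gh$ by the kernel of $\Fh\to F^{(\ell)}$, with projection $\rho$. By the Schur--Zassenhaus theorem, $G\cong F^{(\ell)}\rtimes S_3$. Take $(\bar\lambda,\bar f)\in\mathrm{GT}_0^{(\ell)}$, and lift $\bar\lambda$ to $\lambda\in\Zh^{\times}$. As in Lemma \ref{lem:modular}, the formulas $\sigma_1\mapsto\rho(\sigma_1)^{\lambda}$ and $s\mapsto\bar f^{-1}\rho(s)$ define an epimorphism $\rho':\Gh\to G$.

The conjugacy part of the Schur--Zassenhaus theorem gives $\rho'(s)\sim\rho(s)$ and $\rho'(t)\sim\rho(t)\sim\rho(t)^{\lambda}$. Moreover $H^2(G,\mu)=0$. Indeed, its $\ell$-part embeds in $H^2(F^{(\ell)},\mu)=0$, and its prime-to-$\ell$ part comes from $H^2(S_3,\mu)=0$. Hence $G$ lifts to every central extension of each of its finite quotients. Using such a lift to choose the elements $\tilde c_j$ and $\tilde c_j'$, we see that both lifting invariants are $1$.

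By Corollary \ref{cor:profinite} and Lemma \ref{lem:modular}, we have $\rho'=\rho\circ\Ad(h)\circ\alpha_{\gamma}$ with $h\in\Fh$ and $\gamma=(\lambda,f)$. The element $\rho(h)$ centralizes $x^{\bar\lambda}$, so $\rho(h)=x^j$ for some $j\in\Z_{\ell}$ by \cite{HR}. Evaluating at $s$ gives $\bar f=y^j\rho(f)x^{-j}$. Both $\bar f$ and $\rho(f)$ lie in the commutator subgroup, so $j=0$ and $\rho(f)=\bar f$.
\end{proof}

\section{The Independence of the Pentagon Relation}
In this section, we determine how freely $\GT_0$ acts on the homology of Fermat curves. We then compare the answer with the constraints satisfied by $\GT$ and by Galois groups.

\subsection{The action on Fermat curves}
Fix a prime $n\geq5$, a prime $q\equiv1\pmod n$, and an element $\zeta\in\Z_q^{\times}$ of order $n$. Let $W$ be the kernel of $\Fh\to\Fh^{\mathrm{ab}}/n=(\Z/n)^2$. It is characteristic in $\Fh$. The group $\Delta=\Gh/W$ has order $6n^2$, which is prime to $q$. Its center is trivial, because $S_3$ has trivial center and fixes no nonzero vector of $\Fh/W$.

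Let $M$ be the maximal abelian pro-$q$ quotient of $W$. It is a $\Z_q[\Delta]$-module. For a nonzero triple $(a,b,c)\in(\Z/n)^3$ with $a+b+c=0$, let $M_{abc}$ be the eigenspace on which $x,y,z$ act by $\zeta^a,\zeta^b,\zeta^c$. It is the first homology group of $F$ with coefficients in a nontrivial local system of rank one. Since $F$ has Euler characteristic $-1$, it is free of rank one over $\Z_q$. The group $\Delta$ permutes these eigenspaces by permuting $a,b,c$.

Let $\GT_0[n]$ be the open subgroup defined by $\lambda\equiv1\pmod n$. For $\gamma$ in this subgroup, $x^m$ and $f$ lie in $W$, so $\alpha_{\gamma}$ induces the identity on $\Delta$. Hence it acts on $M$ by a $\Delta$-linear map, and on $M_{abc}$ by a scalar
\[
B_{\gamma}(a,b,c)\in\Z_q^{\times}.
\]
This scalar is symmetric in $a,b,c$, and it is a continuous homomorphism as a function of $\gamma$. For Frobenius elements of $G_{\Q}$ these scalars are essentially Jacobi sums (see \cite{Ih1}).

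Let $\mathcal{X}$ be the set of triples of positive integers with sum $n$. We regard them as triples modulo $n$. The negative of an element of $\mathcal X$ has representatives in $(0,n)$ with sum $2n$, so it does not lie in $\mathcal X$.

\begin{prop}\label{prop:realize}
For every symmetric function $B:\mathcal{X}\to\Z_q^{\times}$ there is an element $\gamma=(1,f)\in\GT_0$ such that $B_{\gamma}=B$ on $\mathcal{X}$.
\end{prop}
\begin{proof}
By compactness it suffices to achieve $B_{\gamma}\equiv B$ modulo $q^k$ for each $k\geq1$. Put
\[
V=\bigoplus_{(a,b,c)\in\mathcal{X}}M_{abc}/q^kM_{abc},
\]
which is a $\Delta$-equivariant quotient of $W$. Let $G$ be the quotient of $\Gh$ by the kernel of $W\to V$, with projection $\rho$. By the Schur--Zassenhaus theorem we can write $G=V\rtimes\Delta$. As $B$ is symmetric, multiplication by $B(a,b,c)$ on each summand is $\Delta$-linear. It extends to an automorphism $\beta$ of $G$ which fixes $\Delta$ pointwise. We claim that $\beta\rho$ is $1$-concordant to $\rho$.

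The element $\rho(x^n)\in V$ is fixed by $x$. Since $x$ acts on each summand by a scalar $\zeta^a\not\equiv1\pmod q$, we get $\rho(x^n)=1$. Thus $\rho(s)$, $\rho(t)$, and $\rho(\sigma_1)$ have orders prime to $q$, and each of them is conjugate to an element of $\Delta$. In particular, $\beta$ preserves their conjugacy classes.

Since $|V|$ and $|\Delta|$ are coprime,
\[
H^2(G,\mu)=H^2(\Delta,\mu)\oplus H^2(V,\mu)^{\Delta}.
\]
The second summand is the group of $\Delta$-invariant alternating bicharacters of $V$. An invariant bicharacter can pair two eigenspaces nontrivially only if their triples are negatives of each other. So the second summand vanishes. Every central extension of $G$ is therefore of the form $V\rtimes\widetilde\Delta$, and $\beta$ lifts to an automorphism $\tilde\beta$ which fixes $\widetilde\Delta$ pointwise. Each lift $\tilde c_j$ of $\rho(c_j)$ is conjugate to an element of $\widetilde\Delta$, so $\tilde\beta(\tilde c_j)\sim\tilde c_j$. Moreover, $\tilde\beta$ fixes $\tilde c_1\tilde c_2\tilde c_3\in\mu$. This proves the claim.

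Theorem \ref{thm:surfaces} gives an automorphism $\alpha$ of weight $1$ with $\rho\alpha=\beta\rho$. By Lemma \ref{lem:modular}, we have $\alpha=\Ad(h)\alpha_{\gamma}$ with $\gamma=(1,f)$. Both $\alpha$ and $\alpha_{\gamma}$ induce the identity on $\Delta$. As $\Delta$ has trivial center, $h\in W$. Hence $h$ acts trivially on $V$, and $\alpha_{\gamma}$ acts on $V$ as $\beta$.
\end{proof}

\subsection{The comparison with $\GT$}
We abbreviate $B_{\gamma}(a,b,-a-b)$ to $B_{\gamma}(a,b)$. The following constraint generalizes the factorization of Jacobi sums into Gauss sums. Its proof is given in Appendix \ref{app}.

\begin{prop}[cf.\ \cite{Ih4}]\label{prop:cocycle}
Let $\gamma\in\GT\cap\GT_0[n]$, and let $a,b,c\in\Z/n$ satisfy $a+b\neq0$ and $b+c\neq0$. Then
\[
B_{\gamma}(a,b)\,B_{\gamma}(a+b,c)\equiv B_{\gamma}(b,c)\,B_{\gamma}(a,b+c)\pmod q .
\]
\end{prop}

\begin{theorem}\label{thm:pentagon}
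The subgroup $\GT$ has infinite index in $\GT_0$. Moreover, there are two dessins of degree $1421$ which lie in the same $\GT_0$-orbit and in different $\GT$-orbits.
\end{theorem}
\begin{proof}
Take $n=7$, and consider the elements
\[
\xi_1=(1,1,5),\qquad \xi_2=(2,2,3),\qquad \xi_3=(1,2,4),\qquad \xi_4=(1,3,3)
\]
of $\mathcal{X}$. No two of them differ by a permutation. Define a homomorphism
\[
\delta:\GT_0[7]\to\F_q^{\times},\qquad \delta(\gamma)=\frac{B_{\gamma}(\xi_1)B_{\gamma}(\xi_2)}{B_{\gamma}(\xi_3)B_{\gamma}(\xi_4)}\bmod q .
\]
It is surjective by Proposition \ref{prop:realize}. It is trivial on $\GT\cap\GT_0[7]$ by Proposition \ref{prop:cocycle} with $(a,b,c)=(1,1,2)$. Hence the index of $\GT$ in $\GT_0$ is at least $q-1$. This holds for all the infinitely many primes $q\equiv1\pmod 7$, so the index is infinite.

Now take $q=29$. For $i=1,\dots,4$, choose a nonzero homomorphism $\phi_i:W\to\F_{29}$ which factors through the projection onto $M_{\xi_i}$. The subgroups
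\[
U_{\pm}=\ker(\pm\phi_1+\phi_2+\phi_3+\phi_4)
\]
have index $49\cdot29=1421$ in $\Fh$. By Proposition \ref{prop:realize}, some element of $\GT_0[7]$ acts by $-1$ on $M_{\xi_1}$ and trivially on the other three lines. It exchanges $U_+$ and $U_-$. So the dessins $\Fh/U_+$ and $\Fh/U_-$ lie in the same $\GT_0$-orbit.

Suppose that they lie in the same $\GT$-orbit. Then there are $\gamma=(\lambda,f)\in\GT$ and $h\in\Fh$ such that $\psi=\Ad(h)\alpha_{\gamma}$ maps $U_+$ onto $U_-$. This means that
\begin{equation}\label{eq:functional}
(-\phi_1+\phi_2+\phi_3+\phi_4)\circ\psi=\nu\,(\phi_1+\phi_2+\phi_3+\phi_4)
\end{equation}
for some $\nu\in\F_{29}^{\times}$. The automorphism $\psi$ acts on $\Fh/W$ by $\lambda$, so $\phi_i\circ\psi$ factors through $M_{\lambda\xi_i}$. By \eqref{eq:functional}, multiplication by $\lambda$ permutes the four triples. Only $\xi_3$ has three distinct entries, so $\lambda\xi_3=\xi_3$ and $\lambda\equiv1\pmod 7$. It follows that $\phi_i\circ\psi=\omega_iB_{\gamma}(\xi_i)\phi_i$, where $\omega_i$ is the seventh root of unity by which $h$ acts. Comparing coefficients in \eqref{eq:functional} gives $\delta(\gamma)^7=-1$. This contradicts $\delta(\gamma)=1$.
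\end{proof}

In particular, these two dessins are not Galois conjugate, although no invariant of $\GT_0$-orbits distinguishes them.

\subsection{The comparison with Galois groups}
Theorem \ref{thm:pentagon} shows that the natural map $G_{\Q}\to\GT_0$ is not surjective. In fact, there is no isomorphism of any kind.

\begin{theorem}\label{thm:galois}
The profinite group $\GT_0$ is not isomorphic to the absolute Galois group of any number field.
\end{theorem}
\begin{proof}
Suppose that $\GT_0\cong G_K$ for a number field $K$. Let $n\geq5$ and $q\equiv1\pmod n$ be primes. The subgroup $\GT_0[n]$ has index at most $n-1$. So it corresponds to an extension $L/K$ of degree at most $n-1$.

Let $k$ be the number of $S_3$-orbits on $\mathcal{X}$. Since $|\mathcal X|=\binom{n-1}{2}$, we have $k\geq(n-1)(n-2)/12$. By Proposition \ref{prop:realize}, the group $G_L$ maps onto $(\Z_q^{\times})^k$, and hence onto $\Z_q^k$. By class field theory, a number field $L$ has at most $[L:\Q]$ independent $\Z_q$-extensions \cite[Theorem 13.4]{Wa}. Therefore
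\[
\frac{(n-1)(n-2)}{12}\leq k\leq[L:\Q]\leq(n-1)[K:\Q].
\]
This fails for large $n$.
\end{proof}

\appendix
\section{Parenthesized Braids}\label{app}
In this appendix, we recall the action of $\GT$ on parenthesized braids and prove Proposition \ref{prop:cocycle}. This is the only place where relation (III) is used.

\subsection{The action of $\GT$}
For a finite set $I$ of labels, the groupoid $\mathrm{PaB}(I)$ has as objects the complete parenthesizations of the orderings of $I$. Its morphisms are the braids which join equal labels. The automorphism group of an object $o$ is a pure braid group, and we write $P(o)$ for its profinite completion. These groupoids are related by relabeling, deleting a strand, doubling a strand, and adjoining a strand on the left or on the right. Under these operations, composition, and inversion, all morphisms are generated by the half twist $\mathbf{b}:12\to21$ and the associator $\mathbf{a}:(12)3\to1(23)$.

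\begin{theorem}[{\cite[Section 4]{Dr}}; see also {\cite[Chapter 11]{Fre}}, \cite{Ho}]\label{thm:drinfeld}
Every $\gamma=(\lambda,f)\in\GT$ acts on the profinite completions of the groupoids $\mathrm{PaB}(I)$. This action fixes the objects, commutes with the operations above, and satisfies
\[
\gamma(\mathbf{b})=\mathbf{b}\,x_{12}^{m},\qquad\gamma(\mathbf{a})=\mathbf{a}\,f(x_{12},x_{23}).
\]
\end{theorem}

In particular, $\gamma$ acts as $\alpha_{\gamma}$ on the quotient $\Fh$ of $P((12)3)$ by the closed subgroup generated by the full twist. Here $x=x_{12}$ and $y=x_{23}$.

\subsection{Proof of Proposition \ref{prop:cocycle}}
Fix $\gamma\in\GT\cap\GT_0[n]$, so that $m\equiv0\pmod n$. For a morphism $u:o\to o'$ of $\mathrm{PaB}(I)$, write $\gamma(u)=u\,w_u$ with $w_u\in P(o)$. By Theorem \ref{thm:drinfeld}, the element $w_u$ is trivial in $P(o)^{\mathrm{ab}}/n$. If $u$ only changes parentheses, then $w_u\in P(o)'$. For $u_*(v)=uvu^{-1}$ we have
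\begin{equation}\label{eq:transport}
\gamma\circ u_*=u_*\circ\Ad(w_u)\circ\gamma .
\end{equation}

We use the labels $I=\{0,1,\dots,k\}$. Let $\Pi(o)\subset P(o)$ be the kernel of the deletion of the strand $0$. It is the profinite fundamental group of a disk with punctures $1,\dots,k$. Given a nonzero tuple $(a_1,\dots,a_k)\in(\Z/n)^k$, define $\chi:P(o)\to\F_q^{\times}$ by
\[
\chi(x_{0i})=\zeta^{a_i},\qquad \chi(x_{ij})=1\quad\text{for } i,j\neq0 .
\]
This character is preserved by $\gamma$ and by all maps $u_*$. Put
\[
H(o)=H_1\big(\Pi(o),\F_q(\chi^{-1})\big),
\]
which is a vector space of dimension $k-1$. Both $\gamma$ and $P(o)$ act on it linearly, and $\Pi(o)$ acts by the scalar $\chi$. Equation \eqref{eq:transport} has two consequences.

\begin{lemma}\label{lem:transport}
Let $u:o\to o'$ be a morphism of $\mathrm{PaB}(I)$.
\begin{enumerate}[(i)]
\item If $u$ only changes parentheses, then $\gamma$ has the same determinant on $H(o)$ and on $H(o')$.
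\item If deleting the strand $0$ turns $u$ into an identity morphism, then $u_*:H(o)\to H(o')$ commutes with $\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (i), the element $w_u\in P(o)'$ acts with determinant $1$. In (ii), the deletion of a strand commutes with $\gamma$, so $w_u\in\Pi(o)$. It therefore acts by $\chi(w_u)=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cocycle}]
First let $k=2$. The quotient by the full twist identifies $\Pi((01)2)$ with $\Fh$. It sends $x_{01}$ to $x$ and $x_{02}$ to a conjugate of $z$. Under this identification $\gamma$ acts as $\alpha_{\gamma}$, and $H((01)2)$ is the reduction modulo $q$ of $M_{a_1,-a_1-a_2,a_2}$. By the symmetry of $B_{\gamma}$ and Lemma \ref{lem:transport}(i), we obtain
\begin{equation}\label{eq:pants}
\gamma\text{ acts on the line }H(0(12))\text{ by }B_{\gamma}(a_1,a_2).
\end{equation}

Now let $k=3$ and $(a_1,a_2,a_3)=(a,b,c)$. Consider $o_1=0((12)3)$. A circle around the punctures $1$ and $2$ cuts the punctured disk into an inner and an outer pair of pants. The value of $\chi$ on this circle is $\zeta^{a+b}\neq1$, so the twisted homology of the circle vanishes. By the Mayer--Vietoris sequence,
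\[
H(o_1)=L_{\mathrm{in}}\oplus L_{\mathrm{out}},
\]
where the two lines are the homology groups of the two pairs of pants. They do not depend on base points, since $\Pi(o_1)$ acts by scalars.

The line $L_{\mathrm{out}}$ is the image of the homology of $0(12)$ under the doubling of the middle strand. By \eqref{eq:pants}, $\gamma$ acts on it by $B_{\gamma}(a+b,c)$. The line $L_{\mathrm{in}}$ is obtained from $0(12)$ by adjoining the strand $3$ on the right and then applying the associator $(0(12))3\to o_1$. This associator becomes an identity when the strand $0$ is deleted. By \eqref{eq:pants} and Lemma \ref{lem:transport}(ii), $\gamma$ acts on $L_{\mathrm{in}}$ by $B_{\gamma}(a,b)$. Hence
\[
\det\big(\gamma\mid H(o_1)\big)\equiv B_{\gamma}(a,b)B_{\gamma}(a+b,c)\pmod q .
\]

Next consider $o_2=0(1(23))$, and cut along a circle around the punctures $2$ and $3$. On this circle $\chi$ takes the value $\zeta^{b+c}\neq1$, so $H(o_2)$ is again the sum of two lines. The outer line comes from doubling the last strand of $0(12)$, and its eigenvalue is $B_{\gamma}(a,b+c)$. The inner line is obtained from $0(23)$ by adjoining the strand $1$ on the left and then applying a morphism $1(0(23))\to o_2$ in which the strand $0$ crosses the strand $1$ once. This morphism also becomes an identity when the strand $0$ is deleted. So the eigenvalue on the inner line is $B_{\gamma}(b,c)$, and
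\[
\det\big(\gamma\mid H(o_2)\big)\equiv B_{\gamma}(b,c)B_{\gamma}(a,b+c)\pmod q .
\]
The objects $o_1$ and $o_2$ differ only by parentheses. By Lemma \ref{lem:transport}(i), the two determinants are equal.
\end{proof}

\begin{thebibliography}{AET}
\bibitem[AET]{AET} A. Alekseev, B. Enriquez, and C. Torossian, \textit{Drinfeld associators, braid groups and explicit solutions of the Kashiwara--Vergne equations}, Publ. Math. IH\'ES 112 (2010), 143--189.
\bibitem[Da]{Da} O. Davidovich, \textit{State sums in two dimensional fully extended topological field theories}, Ph.D. thesis, University of Texas at Austin, 2011.
\bibitem[DG]{DG} V. A. Dolgushev and J. J. Guynee, \textit{GT-shadows for the gentle version of the Grothendieck--Teichm\"uller group}, preprint, 2024.
\bibitem[Dr]{Dr} V. G. Drinfeld, \textit{On quasitriangular quasi-Hopf algebras and a group closely connected with $\mathrm{Gal}(\overline{\Q}/\Q)$}, Leningrad Math. J. 2 (1991), 829--860.
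\bibitem[DT]{DT} N. M. Dunfield and W. P. Thurston, \textit{Finite covers of random $3$-manifolds}, Invent. Math. 166 (2006), 457--521.
\bibitem[El]{El} J. S. Ellenberg, \textit{Galois invariants of dessins d'enfants}, Proc. Sympos. Pure Math. 70, Amer. Math. Soc., 2002, 27--42.
\bibitem[Fre]{Fre} B. Fresse, \textit{Homotopy of operads and Grothendieck--Teichm\"uller groups, Part 1}, Math. Surveys Monogr. 217, Amer. Math. Soc., 2017.
\bibitem[Fr]{Fr} M. D. Fried, \textit{Alternating groups and moduli space lifting invariants}, Israel J. Math. 179 (2010), 57--125.
\bibitem[FV]{FV} M. D. Fried and H. V\"olklein, \textit{The inverse Galois problem and rational points on moduli spaces}, Math. Ann. 290 (1991), 771--800.
\bibitem[Gr]{Gr} A. Grothendieck, \textit{Esquisse d'un programme}, in Geometric Galois actions 1, London Math. Soc. Lecture Note Ser. 242, 1997, 5--48.
\bibitem[Gu]{Gu} P. Guillot, \textit{An elementary approach to dessins d'enfants and the Grothendieck--Teichm\"uller group}, Enseign. Math. 60 (2014), 293--375.
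\bibitem[HR]{HR} W. Herfort and L. Ribes, \textit{Torsion elements and centralizers in free products of profinite groups}, J. Reine Angew. Math. 358 (1985), 155--161.
\bibitem[Ho]{Ho} G. Horel, \textit{Profinite completion of operads and the Grothendieck--Teichm\"uller group}, Adv. Math. 321 (2017), 326--390.
\bibitem[HS1]{HS1} D. Harbater and L. Schneps, \textit{Approximating Galois orbits of dessins}, in Geometric Galois actions 1, London Math. Soc. Lecture Note Ser. 242, 1997, 205--230.
\bibitem[HS2]{HS2} D. Harbater and L. Schneps, \textit{Fundamental groups of moduli and the Grothendieck--Teichm\"uller group}, Trans. Amer. Math. Soc. 352 (2000), 3117--3148.
\bibitem[Ih1]{Ih1} Y. Ihara, \textit{Braids, Galois groups, and some arithmetic functions}, Proc. ICM (Kyoto, 1990), 99--120.
\bibitem[Ih2]{Ih2} Y. Ihara, \textit{On the stable derivation algebra associated with some braid groups}, Israel J. Math. 80 (1992), 135--153.
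\bibitem[Ih3]{Ih3} Y. Ihara, \textit{On the embedding of $\mathrm{Gal}(\overline{\Q}/\Q)$ into $\GT$}, in The Grothendieck theory of dessins d'enfants, London Math. Soc. Lecture Note Ser. 200, 1994, 289--321.
\bibitem[Ih4]{Ih4} Y. Ihara, \textit{On beta and gamma functions associated with the Grothendieck--Teichm\"uller group}, in Aspects of Galois theory, London Math. Soc. Lecture Note Ser. 256, 1999, 144--179.
\bibitem[JM]{JM} A. Jaikin-Zapirain and I. Morales, \textit{Prosolvable rigidity of surface groups}, preprint, 2023.
\bibitem[Li]{Li} C. Livingston, \textit{Stabilizing surface symmetries}, Michigan Math. J. 32 (1985), 249--255.
\bibitem[LS]{LS} P. Lochak and L. Schneps, \textit{Open problems in Grothendieck--Teichm\"uller theory}, Proc. Sympos. Pure Math. 74, Amer. Math. Soc., 2006, 165--186.
\bibitem[RZ]{RZ} L. Ribes and P. Zalesskii, \textit{Profinite groups}, 2nd ed., Springer, 2010.
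\bibitem[Sc]{Sc} I. Schur, \textit{\"Uber die Darstellung der symmetrischen und der alternierenden Gruppe durch gebrochene lineare Substitutionen}, J. Reine Angew. Math. 139 (1911), 155--250.
\bibitem[Se]{Se} J.-P. Serre, \textit{Rel\`evements dans $\widetilde{A}_n$}, C. R. Acad. Sci. Paris 311 (1990), 477--482.
\bibitem[So]{So} K. S\"ozer, \textit{Two-dimensional extended homotopy field theories}, arXiv:1909.04187.
\bibitem[Tu1]{Tu1} V. Turaev, \textit{On certain enumeration problems in two-dimensional topology}, Math. Res. Lett. 16 (2009), 515--529; arXiv:0804.1489.
\bibitem[Tu2]{Tu2} V. Turaev, \textit{Homotopy quantum field theory}, EMS Tracts Math. 10, 2010.
\bibitem[Wa]{Wa} L. C. Washington, \textit{Introduction to cyclotomic fields}, 2nd ed., Springer, 1997.
\end{thebibliography}

\end{document}
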